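\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{waxiom}{W}
\newtheorem{saxiom}{S}
\newtheorem{cbaxiom}{CB}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\M}[2]{\overline{\mathcal M}_{#1,#2}}
\newcommand{\Sb}{\overline{\mathcal S}}
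\newcommand{\ba}{\mathbf{a}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\jw}{\mathfrak{j}}
\newcommand{\im}{\mathsf{i}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\fb}{\mathsf{b}}
\newcommand{\fc}{\mathsf{c}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\br}[1]{\left\langle#1\right\rangle}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PH}{PH}
\DeclareMathOperator{\SL}{SL}

\title{All--genus reconstruction of FJRW theory from Gepner models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a closed formula, in every genus, for the FJRW classes with narrow insertions of a Fermat polynomial with an arbitrary admissible group. The formula is written at the non--semisimple point itself and applies to theories that have no semisimple point, such as that of the quintic. It represents each class by the differential form that the Gepner model predicts for it, a Hermitian pairing of conformal blocks of $N=2$ minimal models.

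The formula comes from an identity on the moduli space of $r$--spin curves, before any pushforward. A spin structure acts on the conformal blocks as a parity operator, and Witten's class is the expectation value of this operator. As an application we show that all narrow descendant invariants of the mirror quintic pair are nonnegative, and that they bound those of the quintic in absolute value.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cohomological field theory (CohFT) is a collection of classes $\Lambda_{g,n}(v_1,\dots,v_n)$ on the moduli spaces $\M{g}{n}$ of stable curves, multilinear in the vectors of a state space and compatible with the gluing of curves \cite{KM}. The Landau--Ginzburg A model is the CohFT that Fan, Jarvis and Ruan \cite{FJR} attach to a quasihomogeneous polynomial $W$ and a group $G$ of its diagonal symmetries. We are concerned with two questions about it.

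\subsection*{Reconstruction at a non--semisimple point}
The theorem of Givental and Teleman \cite{T} gives a formula for a semisimple CohFT in all genera. Apart from trivial cases, FJRW theory is not semisimple. Sometimes it can be deformed to a semisimple point, as in \cite{PPZ}. In genus zero one can use concavity instead. This is how Basalaev and Priddis \cite{BP} reconstruct the theory of $(x^4+y^4+z^2,G_{max})$, as a non--equivariant limit of a basic theory with more variables.

Neither method reaches the higher genus theory of a general pair. The Fermat quintic with its smallest admissible group has no semisimple point and is not concave in positive genus. Gu\'er\'e \cite{Gue} computes products of FJRW classes with $\lambda_g$, and Li, Shen and Zhou \cite{LSZ} solve the Fermat cubic with quasimodular forms. One would like a formula for the classes themselves that does not depend on such special features.

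\subsection*{Landau--Ginzburg/Gepner correspondence}
Physics suggests where to look. The Landau--Ginzburg model of $x^r$ should be described by the $N=2$ minimal model of level $r-2$ \cite{VW}. A Fermat pair $(W,G)$ should then be described by an orbifold of a tensor product of minimal models. These orbifolds are the conformal field theories that Gepner \cite{Gep} proposed as exact solutions of Calabi--Yau sigma models. Witten \cite{W} found the $r$--spin class by a path integral argument that starts from the minimal model.

The resulting prediction is that FJRW classes are the de Rham classes of forms built from conformal blocks. On the mathematical side, Moriwaki \cite{Mo} attaches a two--dimensional topological field theory to a unitary $N=(2,2)$ full vertex algebra. This is the part of the expected structure that lies in $H^0(\M{g}{n})$.

\medskip
\noindent{\bf In this paper} we prove the prediction in all genera, for every Fermat polynomial and every admissible group. This also answers the first question for these pairs. The minimal model gives a closed holomorphic $D$--form $\alpha$ on the moduli space of curves, with values in a unitary local system. Here $D$ is the complex degree of Witten's class. To an $r$--spin structure $L$ we attach a flat endomorphism $P_L$ of this local system. Theorem~\ref{thm:spin} states that Witten's class on the moduli space of spin curves is
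\[
c_{g,\ba}=\left[\,\im^{D^2}\br{P_L\,\alpha,\alpha}\,\right].
\]
Multiplying these identities and summing over the $(W,G)$--structures gives Theorem~\ref{thm:fjrw}:
\[
\Lambda^{W,G}_{g,n}=\left[\,\im^{D^2}\br{R_G\,\alpha_W,\alpha_W}\,\right],
\qquad R_G=|G|^{-g}\sum_{\bL}P_{\bL}.
\]
The form $\alpha_W$ does not depend on $G$. The group enters only through the operator $R_G$, which lies in the group algebra of a finite Heisenberg group.

This has a numerical consequence. Let $G^T$ be the Berglund--H\"ubsch--Henningson dual of $G$. Then in every genus the descendant invariants satisfy (Corollary~\ref{cor:positive})
\[
\left|\br{\tau_{b_1}(h_1)\cdots\tau_{b_n}(h_n)}_g^{W,G}\right|\ \le\ \br{\tau_{b_1}(h_1)\cdots\tau_{b_n}(h_n)}_g^{W,G+G^T}.
\]
For the quintic, the right side is the invariant of the mirror pair.

The identity for $c_{g,\ba}$ has to be proved before pushforward, because the class of the quintic is the pushforward of $c_{g,\ba}^5$. The uniqueness theorem of \cite{PPZ} rests on Teleman's theorem and concerns only the pushforward of $c_{g,\ba}$. We replace it by a reconstruction theorem on the spin moduli space. Its proof combines Harer's vanishing theorem with weights, a method due to Arbarello and Cornalba \cite{AC}.

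Several other ingredients are borrowed. The minimal model is realized as in \cite{KS} and twisted as in \cite{EY}. The recipe for $\alpha$ is the usual one of topological conformal field theory \cite{Get}. We extend conformal blocks to a stack of orbifold curves as in \cite{Go}. The operators $P_L$ are built from the loop operators of \cite{V}, and $\br{P_L\alpha,\alpha}$ is a finite analogue of the Wigner function in the form given in \cite{R}.

We treat only narrow insertions at the marked points. There is no restriction on the nodes, so all contributions of broad sectors to these classes are included. We do not evaluate the resulting integrals.

\subsection*{Organization of the paper}
Section~\ref{sec:fjrw} recalls spin curves and FJRW classes. Section~\ref{sec:rec} proves the reconstruction theorem. Section~\ref{sec:blocks} constructs $\alpha$, and Section~\ref{sec:parity} constructs $P_L$ and the metric. Section~\ref{sec:main} proves the two formulas and the inequality.

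\section{Definition of FJRW theory}\label{sec:fjrw}

Fix $r\ge2$ and put $k=r-2$, $\xi=e^{\pi\im/r}$, $\zeta=\xi^2$. Throughout, $n\ge1$ and $2g-2+n>0$. Homology and cohomology have complex coefficients.

\subsection{Moduli of spin curves}
Fix an integer $d$ divisible by $4r$. Let $\M{g}{n}(d)$ be the stack of stable curves with balanced orbifold structure of order $d$ at the nodes. It is smooth and has the same cohomology as $\M{g}{n}$. Locally it is obtained by writing each smoothing parameter of a node as $q=s^d$.

Let $\ba\in\{0,\dots,k\}^n$ satisfy $|\ba|:=\sum a_i\equiv2g-2 \pmod r$. The isomorphism classes of line bundles $L$ with
\[
L^{\otimes r}\cong\omega_C\left(-\textstyle\sum a_ip_i\right)
\]
form an \'etale cover $\Sb_{g,\ba}\to\M{g}{n}(d)$ of degree $r^{2g}$ \cite{Ch2}. We call $a_i$ the \emph{type} of $p_i$. The two branches of a node have types $a,a'\in\ZZ/r$ with $a+a'=k$. The node is \emph{broad} if $a=-1$ and \emph{narrow} otherwise.

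On a smooth curve, $L$ assigns a winding number $w_L(\gamma)\in\ZZ/r$ to each oriented simple closed curve $\gamma$ avoiding the markings \cite{HJ}. A small counterclockwise loop around $p_i$ has winding number $a_i+1$. Reversing the orientation changes the sign. If $\gamma_1,\dots,\gamma_b$ bound, on their right, a subsurface of genus $h$ without markings, then
\begin{equation}\label{e:wsum}
\textstyle\sum_i w_L(\gamma_i)=2h-2+b .
\end{equation}
Let $T_\gamma$ be the Dehn twist. Choose the sign of the intersection form so that $[T_\gamma\delta]=[\delta]+\br{\gamma,\delta}[\gamma]$. Then
\begin{equation}\label{e:wtwist}
w_L(T_\gamma\delta)=w_L(\delta)+\br{\gamma,\delta}w_L(\gamma).
\end{equation}
The values of $w_L$ on a geometric symplectic basis are arbitrary and determine $L$. Pinching $\gamma$ gives a node whose branch on the right of $\gamma$ has type $w_L(\gamma)-1$.

\subsection{Axioms of Witten's class}
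Witten's class is
\[
c_{g,\ba}\in H^{2D}(\Sb_{g,\ba}),\qquad D=\frac{k(g-1)+|\ba|}{r}.
\]
Its sign is chosen so that it equals $c_{top}((R^1\pi_*L)^\vee)$ in the concave case. It is equivariant under permutations of the markings and has the following properties \cite{JKV,PV,Po,Ch1}.

\begin{waxiom}[Narrow nodes]
On a boundary divisor with a narrow node, $c_{g,\ba}$ is the pullback of the class of the normalization. For a disconnected normalization this means the product of the two classes.
\end{waxiom}

\begin{waxiom}[Broad trees]
The class vanishes on a boundary divisor with a broad separating node.
\end{waxiom}

\begin{waxiom}[Initial values]
In genus zero, $c_{0,\ba}=1$ if $D=0$. If $r\ge3$, then $c_{0,(1,1,k,k)}$ has degree $1/r$ on $\M{0}{4}$. The class $c_{1,(0)}$ equals $1-r$ on the component where $L$ is trivial.
\end{waxiom}

\subsection{FJRW classes of a Fermat polynomial}\label{ss:fermat}
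Let $W=x_1^{r_1}+\dots+x_N^{r_N}$, and take $d$ divisible by all $4r_j$. We write $G_{max}=\prod_j\ZZ/r_j$ additively. A subgroup $G$ is \emph{admissible} if it contains $\jw=(1,\dots,1)$. An element is \emph{narrow} if all its components are nonzero.

Take narrow elements $h_1,\dots,h_n\in G$ with $\sum h_i=(2g-2+n)\jw$; without this condition the class is zero. Let $\ba^{(j)}$ have entries $h_{ij}-1\in\{0,\dots,r_j-2\}$. A \emph{$(W,G)$--structure} on a smooth curve is a tuple $\bL=(L_1,\dots,L_N)$ of $r_j$--spin structures of types $\ba^{(j)}$ with $(w_{L_j}(\gamma))_j\in G$ for all $\gamma$. These tuples form a torsor under $H^1(C,G)$. Their closure is a union of components of the fiber product of the spin moduli spaces. The FJRW class is
\begin{equation}\label{e:fjrw}
\Lambda^{W,G}_{g,n}(h_1,\dots,h_n)=|G|^{-g}\sum_{\bL}\ \prod_{j=1}^N c_{g,\ba^{(j)}}(L_j)\ \in H^*(\M{g}{n}),
\end{equation}
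where the sum is the pushforward along this cover of degree $|G|^{2g}$. See \cite{FJR}, and \cite{CLL} for the comparison of the analytic and algebraic classes. Another common convention differs by $(-1)^D$ in complex degree $D$. The descendant invariant $\br{\tau_{b_1}(h_1)\cdots\tau_{b_n}(h_n)}_g^{W,G}$ is the integral of \eqref{e:fjrw} against $\prod\psi_i^{b_i}$.

\section{Reconstruction on the moduli of spin curves}\label{sec:rec}

\subsection{Spin systems}
In our realization of the minimal model every type appears twice. We therefore use the set of \emph{labels}
\[
I=\{m\in\ZZ/2r \mid m\ne0,r\}.
\]
The type of $m$ is the number $a(m)\in\{0,\dots,k\}$ congruent to $m-1$ modulo $r$. Thus $a(-m)=k-a(m)$. A tuple $\bmm\in(\ZZ/2r)^n$ is \emph{balanced} in genus $g$ if $\sum m_i=2g-2+n$. Every $\ba$ as above is the tuple of types of a balanced $\bmm\in I^n$.

A \emph{spin system} is a collection of classes $\Omega_{g,\bmm}\in H^{2D}(\Sb_{g,a(\bmm)})$, indexed by balanced $\bmm\in I^n$, that satisfies four axioms.

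\begin{saxiom}[Symmetry]
The classes are equivariant under permutations of the markings.
\end{saxiom}

\begin{saxiom}[Cutting trees]
On a divisor with a narrow separating node, $\Omega_{g,\bmm}$ restricts to $\Omega_{g_1,(\bmm_1,m)}\otimes\Omega_{g_2,(\bmm_2,-m)}$, where $m$ makes both tuples balanced. On a divisor with a broad separating node it restricts to zero.
\end{saxiom}

\begin{saxiom}[Cutting narrow loops]
On a divisor with a narrow nonseparating node with a branch of type $a$, it restricts to $\frac12\sum_{a(m)=a}\Omega_{g-1,(\bmm,m,-m)}$.
\end{saxiom}

\begin{saxiom}[Initial values]
If $n=3$ and $D=0$, then $\Omega_{0,\bmm}=1$. If $r\ge3$, then $\Omega_{0,(2,2,-1,-1)}$ has degree $1/r$. The class $\Omega_{1,(1)}$ equals $1-r$ where $L$ is trivial.
\end{saxiom}

Nothing is assumed at broad nonseparating nodes. By W1--W3, the classes $c_{g,a(\bmm)}$ form a spin system.

\begin{theorem}\label{thm:rec}
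Every spin system satisfies $\Omega_{g,\bmm}=c_{g,a(\bmm)}$.
\end{theorem}

\subsection{Reconstruction in genus zero}

\begin{lemma}\label{l:genus0}
Theorem~\ref{thm:rec} holds for $g=0$.
\end{lemma}

\begin{proof}
This is the usual WDVV argument. Extend both systems by zero to unbalanced tuples. Each becomes a genus zero CohFT with basis $e_m$, $m\in I$, and pairing $\eta(e_m,e_{m'})=\delta_{m+m',0}$. In both, $e_me_{m'}$ equals $e_{m+m'-1}$ if $a(m)+a(m')\le k$, and is zero otherwise.

Boundary strata span the homology of $\M{0}{n}$, so it suffices to compare the integrals of the classes. These vanish unless $|\ba|=k+r(n-3)$. Suppose the difference $\Delta$ of the integrals is nonzero for some $n\ge4$, and take $n$ minimal. For a list $S$ of $n-3$ vectors, WDVV gives
\begin{equation}\label{e:wdvv}
\Delta(xy,z,u,S)+\Delta(x,y,zu,S)=\Delta(xz,y,u,S)+\Delta(x,z,yu,S).
\end{equation}
Choose $\bmm$ with $\Delta\ne0$ and types $a_1\ge a_2\ge\dots\ge a_n$, so that $a_1+a_2$ is maximal. If $a_3\ge2$, take $x=e_{m_3-1}$, $y=e_2$, $z=e_{m_1}$, $u=e_{m_2}$. The last three terms of \eqref{e:wdvv} vanish by maximality, which is a contradiction.

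Hence $a_3\le1$ and $k+r(n-3)\le2k+n-2$. This forces $n=4$, $r\ge3$ and $\ba=(k,k,1,1)$. Now take $y=e_{r+1}$, let $z$ be an entry of type $k$, and let $x,u$ be two other entries. Then $zu=xz=0$, so \eqref{e:wdvv} shows that adding $r$ to the labels of $x$ and $u$ preserves $\Delta$. These moves connect all balanced tuples of this type. So $\Delta=0$ by S4.
\end{proof}

\subsection{Homology of the spin moduli space}
Let $g\ge1$, and suppose that all types are $0$ or $1$. Call the markings of type $1$ \emph{charged}, and let $\nu$ be their number. Write
\[
\nu=2g-2+rt,\qquad\text{so that}\qquad D=g-1+t.
\]
Give the charged markings a weight strictly between $1/(k+1)$ and $1/k$, and give the others a very small weight. (For $k=0$ there are no charged markings.) In Hassett's moduli space \cite{Has} with these weights, a set of markings may coincide if and only if at most $k$ of them are charged. A rational tail must carry more than $k$ charged markings.

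Let $X$ be the smooth proper stack of spin structures on the $d$--stable version of these curves. Let $\cB\subset X$ be the locus of curves with a node that is separating or narrow.

\begin{lemma}\label{l:homology}
If $(g,\nu)\ne(1,0)$, then $H_{2D}(X)$ is spanned by the images of the homology of the normalized components of $\cB$.
\end{lemma}

\begin{proof}
Write $\PH_j(Y)$ for the lowest weight part $W_{-j}H_j^{BM}(Y)$ of Borel--Moore homology. We use four consequences of \cite{De}.
\begin{itemize}
\item If $Y$ is smooth and proper, then $\PH_j(Y)=H_j(Y)$.
\item If $Z\subset Y$ is closed, then $\PH_j(Z)\to\PH_j(Y)\to\PH_j(Y\setminus Z)\to0$ is exact.
\item A proper surjection induces a surjection on $\PH_j$.
\item The spaces $H_j(\cB)$ and $\PH_j(\cB)$ have the same image in $H_j(X)$.
\end{itemize}
We also use Harer's theorem \cite{Har}. With coefficients in any complex local system, $H_j^{BM}(\cM_{h,b})$ vanishes for $j<2h-2+b$ if $h,b\ge1$. It vanishes for $j<b-3$ if $h=0$, and for $j<2h-1$ if $b=0$.

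Stratify $X\setminus\cB$ by dual graphs. It suffices to show that $\PH_{2D}$ of each stratum is spanned by compact cycles that are homologous in $X$ to cycles in $\cB$.

\emph{Step 1: smooth curves.}
Let $Y$ be the space of smooth spin curves on which all markings are allowed to coincide. It is smooth and proper over $\cM$, where $\cM=\cM_g$ for $g\ge2$. For $g=1$ we take $\cM=\cM_{1,1}$, with a charged marking as origin. The stratum is the complement in $Y$ of the loci $Y_J$ where a set $J$ of $k+1$ charged markings coincide.

The Borel--Moore homology of $\cM$ vanishes below degree $2g-1$. So only the homology of the fibers in degrees $j\le2t-1$ contributes to $H_{2D}^{BM}(Y)$. We may assume $t\ge1$.

A fiber is an abelian cover of a power of $C$. Its homology is the sum, over the rank one local systems $\chi$ on $C$ with $\chi^r=1$, of
\[
H_*(C,\chi)^{\otimes\nu}\otimes H_*(C)^{\otimes(n-\nu)}.
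\]
For $g=1$ the factor of the origin is replaced by the class of a point. If $\chi\neq1$, the summand is zero for $g=1$, and lies in degrees at least $\nu\ge2t$ for $g\ge2$. If $\chi=1$, a K\"unneth generator of degree $j\le2t-1$ has a point class in at least
\[
\nu-2t+1=2g-2+kt+1\ge k+1
\]
charged factors. It therefore comes from the fiber of some $Y_J$.

The Leray spectral sequences of $Y$ and of the $Y_J$ degenerate, and the local systems involved are semisimple. Hence $\bigoplus_JH_{2D}^{BM}(Y_J)\to H_{2D}^{BM}(Y)$ is onto. So $\PH_{2D}$ of the stratum is zero.

\emph{Step 2: nodal curves.}
Now all nodes are broad and nonseparating. Let the component $v$ have genus $g_v$, $b_v\ge2$ branches of nodes, and $n_v$ markings, of which $\nu_v$ are charged. Put $e_v=2g_v-2+b_v$. The existence of $L$ on this component gives $\nu_v=e_v+rt_v$ with $t_v\in\ZZ$. Then $2D=\sum_v(e_v+2t_v)$.

Let $Y_v$ be the moduli space of such components, with the markings allowed to coincide with one another. The stratum is a finite quotient of an open subset of a finite \'etale cover of $\prod Y_v$. If $e_v>0$, then $Y_v$ is fibered over $\cM_{g_v,b_v}$ in powers of affine curves. If $e_v=0$, then $Y_v=(\CC^*)^{n_v-1}$. In both cases, its Borel--Moore homology with any local coefficients vanishes below degree
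\[
u_v=n_v+e_v-\delta_{g_v,0}.
\]
These bounds add for products. We have
\[
u_v-(e_v+2t_v)=(n_v-\nu_v)+\frac{k\nu_v+2e_v}{r}-\delta_{g_v,0}.
\]
The fraction equals $\nu_v-2t_v$, so the first two terms are nonnegative integers. By stability they are not both zero. Thus $u_v\ge e_v+2t_v$, and $\PH_{2D}$ of the stratum vanishes unless equality holds for all $v$.

Equality requires $g_v=0$ and leaves three cases.
\begin{itemize}
\item[(a)] $(e_v,\nu_v,n_v)=(0,0,1)$, and $Y_v$ is a point.
\item[(b)] $(e_v,\nu_v,n_v)=(1,1,1)$, and $Y_v=\PP^1\setminus\{0,1,\infty\}$.
\item[(c)] $r=3$, $(e_v,\nu_v,n_v)=(0,3,3)$, and $Y_v=(\CC^*)^2$.
\end{itemize}
Indeed, if the fraction is $1$, then $\nu_v=1+2t_v\ge0$ and $e_v=1-kt_v\ge0$.

\emph{Step 3: the remaining strata.}
Each component of the cover of $\prod Y_v$ is now finitely covered by a product of $2D$ smooth affine curves. The space $\PH_{2D}$ of this product is the tensor product of the spaces $\PH_1$ of the curves. A finite \'etale cover of $\CC^*$ has $\PH_1=0$, so we may discard case (c). For any smooth curve, $\PH_1$ is spanned by compact cycles. Hence so is $\PH_{2D}$ of the stratum.

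With only cases (a) and (b) present, $\nu=2g-2$, and so $g\ge2$. The nodal curve is rigid, and only the charged markings move. Along a compact cycle they stay away from the nodes. Smooth all nodes with fixed small parameters. This moves the cycle into the fiber of $X\to\overline{\cM}_g$ over a smooth curve.

That map is a proper submersion over $\cM_g$. We can therefore transport the cycle and specialize it to the fiber over a curve with a separating node. This fiber lies in $\cB$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rec}}
Put $\delta_{g,\bmm}=\Omega_{g,\bmm}-c_{g,a(\bmm)}$. We use lexicographic induction on $(g,|\ba|)$. By Lemma~\ref{l:genus0} we may assume $g\ge1$.

If $a(m_i)\ge2$, replace $m_i$ by the two labels $m_i-1$ and $2$. By S2 and S4, the old $\delta$ is the restriction of the new one to the divisor where the two markings collide. This does not change $|\ba|$. So we may assume that all types are $0$ or $1$.

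Suppose $(g,\nu)=(1,0)$. Then $\delta$ is a locally constant function. Placing all markings on a rational tail reduces us to $\delta_{1,(1)}$. It vanishes on the trivial component by S4. Every other component contains a curve with a narrow node, so $\delta$ vanishes there by S3 and Lemma~\ref{l:genus0}.

In the other cases we first show that $\delta$ is pulled back from $X$. Lowering the weights across one wall at a time factors Hassett's reduction morphism into blow--ups \cite[Section~4]{Has}. The center of each is the locus $Z_J$ where a set $J$ of markings coincide, and the exceptional divisor is $\PP^{|J|-2}\times Z_J$. The centers are transverse to the nodal boundary, so the spin covers, up to passing to coarse spaces, are related in the same way.

Each such $J$ contains at most $k$ charged markings. On the corresponding rational tail both systems are equal to $1$. Hence the restriction of $\delta$ to the exceptional divisor is pulled back from $Z_J$. By the blow--up formula for cohomology, $\delta$ descends at every step.

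Next, $\delta$ vanishes on each normalized component of $\cB$. For a broad separating node this is S2. For a narrow node that does not cut off a rational tail, it follows by induction on $g$. A rational tail with a narrow node carries at least $r$ charged markings, so the other component has smaller $|\ba|$, and induction applies again. Lemma~\ref{l:homology} now gives $\delta=0$. \qed

\section{Conformal blocks of the minimal model}\label{sec:blocks}

\subsection{State space}
Let $\cL_\ell$, $0\le\ell\le k$, be the simple integrable modules of $\widehat{\mathfrak{sl}}_2$ of level $k$, with standard currents $\sE,\sF,\sH$. Let $v_{\ell}$ and $v_{-\ell}$ be the highest and lowest weight vectors of the top level of $\cL_\ell$. Let $\cF$ be the Fock space of two fermions $\fb,\fc$ of conformal weights $1,0$, with $\fc(z)\fb(w)\sim(z-w)^{-1}$. Put $\sN=\no{\fc\fb}$.

Set $U_\ell=\cL_\ell\otimes\cF$. The Virasoro field $\sT^U$ of the vertex superalgebra $U_0$ has central charge $3k/r-2=1-6/r$. Define
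\begin{gather*}
\sQ=\sE\fc,\qquad \sG=\tfrac1r\sF\fb,\qquad \sJ=\tfrac1r(\sH+k\sN),\qquad \sK=\sH-2\sN,\\
\sT^V=\tfrac1{4r}\no{\sK\sK}-\tfrac1{2r}\partial\sK,\qquad \sT=\sT^U-\sT^V.
\end{gather*}
The fields $\sQ$ and $\sG$ are odd and primary, of weights $1$ and $2$. Each anticommutes with itself. With $\sT^{\cL}$ the Sugawara field, one has
\[
\no{\sE\sF}=r\sT^{\cL}-\tfrac14\no{\sH\sH}+\tfrac12\partial\sH,\qquad
\sT^{\cF}=\no{\partial\fc\,\fb}=\tfrac12\no{\sN\sN}+\tfrac12\partial\sN .
\]
These identities give
\begin{equation}\label{e:ope}
\sQ(z)\sG(w)\sim\frac{k/r}{(z-w)^3}+\frac{\sJ(w)}{(z-w)^2}+\frac{\sT(w)}{z-w}.
\end{equation}
The fields $\sQ,\sG,\sJ,\sT$ commute with $\sK$. They generate the twisted $N=2$ minimal model \cite{KS,EY}. We index modes so that the $p$--th mode lowers the conformal weight by $p$.

The algebra $\cL_0$ contains the lattice vertex algebra of $\ZZ\sH$, and $\cF$ is that of $\ZZ\sN$; see \cite{DL}. Hence $U_0$ contains the lattice vertex algebra $V$ of $\ZZ\sK$, where $\sK$ has square length $2r$. We give $V$ the Virasoro field $\sT^V$, of central charge $1-6/r$. Then $V$ is rational, $C_2$--cofinite and of CFT type, although it is not self--dual \cite{DM}.

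The simple $V$--modules are $V_m$, $m\in\ZZ/2r$. The module $V_m$ is the sum of the Fock spaces generated by vectors $e^\kappa$ of $\sK_0$--charge $\kappa\equiv m-1\pmod{2r}$. The weight of $e^\kappa$ is $((\kappa+1)^2-1)/4r$. The dual of $V_m$ is $V_{-m}$, and we normalize the pairing by $|(e^\kappa,e^{-2-\kappa})|=1$.

A field that commutes with $\sT^V$ commutes with $V$ \cite{FZ}. So $\sQ,\sG,\sJ,\sT$ act on the multiplicity spaces in
\[
U_\ell=\bigoplus_{m\in\ZZ/2r}M_{\ell,m}\otimes V_m .
\]
The invariant form of $U_\ell$ pairs $M_{\ell,m}$ with $M_{\ell,-m}$. Represent $m\in I$ by an integer with $0<|m|<r$, and put $\ell(m)=|m|-1$. The next lemma is the list of chiral primary states of \cite{LVW}.

\begin{lemma}\label{l:ground}
The operator $\sT_0$ is nonnegative on each $M_{\ell,m}$. Its kernel is zero unless $m\in I$ and $\ell=\ell(m)$. In that case it is spanned by one vector $\phi_m$, and
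\[
\sQ_0\phi_m=0,\qquad \sG_p\phi_m=0\ \ (p\ge0),\qquad \sJ_0\phi_m=\tfrac{a(m)}{r}\phi_m .
\]
Up to nonzero scalars, $\phi_{\ell+1}\otimes e^{\ell}=v_\ell\otimes\vac$ and $\phi_{-\ell-1}\otimes e^{-\ell-2}=v_{-\ell}\otimes\fc$.
\end{lemma}

\begin{proof}
The module $U_\ell$ has a positive Hermitian form with $\sE_p^*=\sF_{-p}$ and $\fc_p^*=\fb_{-p}$. Thus $\sQ_p^*=r\sG_{-p}$. By \eqref{e:ope},
\[
0\le[\sQ_p,\sG_{-p}]=\sT_0+p\sJ_0+\tfrac kr\tbinom p2 .
\]
Taking $p=0$ shows that $\sT_0\ge0$ and that $\sQ_0,\sG_0$ kill its kernel. So do the $\sG_p$ with $p>0$, since they lower $\sT_0$. Taking $p=\pm1$ shows that $0\le r\sJ_0\le k$ on the kernel.

Let $\phi$ be an eigenvector of $\sJ_0$ in the kernel. Since $\sN=\sJ-\sK/r$, we can choose $\kappa$ so that $\sN_0$ equals $0$ or $1$ on $\phi\otimes e^\kappa$. In both cases the eigenvalue $h$ of $\sH_0$ satisfies $|h|\le k$ and $|\kappa+1|=|h|+1$. Let $j\ge0$ be the level of this vector in $U_\ell$. The equation $\sT^U_0=\sT^V_0$ reads
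\[
4rj=(|h|-\ell)(|h|+\ell+2).
\]
But $|h|-\ell\le2j$ and $|h|+\ell+2<2r$. Hence $j=0$ and $|h|=\ell$. This leaves the two stated vectors, and both do lie in the kernel.
\end{proof}

We scale these vectors so that $|(\phi_m,\phi_{-m})|=1$.

\subsection{Axioms of conformal blocks}
Consider one of the vertex algebras $\cL_0$, $\cF$, $V$, with central charge $c$. Take a curve with marked points and formal coordinates, and a simple module at each point. A \emph{conformal block} is a functional on the tensor product of the modules whose correlation functions extend over the punctured curve \cite{FB}. We denote the three spaces of blocks by $\LL$, $\FF$ and $\VV$.

We use the following results. For CB1--CB3 see \cite{TUY,BK,AU2} in the case of $\cL_0$, \cite{AU1,AU2} in the case of $\cF$, and \cite{FB,DGT,Gui,GZ} in the case of $V$. The last four references do not assume self--duality.

\begin{cbaxiom}[Propagation]
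Adding a marked point that carries the vacuum module does not change the space of blocks.
\end{cbaxiom}

\begin{cbaxiom}[Connection]
The elements $\theta\in\bigoplus_i\CC(\!(z_i)\!)\partial_{z_i}$ act transitively, by vector fields $X_\theta$, on the space of smooth curves with coordinates. The vector $X_\theta$ is zero exactly when $\theta$ extends to the punctured curve. The blocks form a vector bundle of finite rank with a projectively flat connection
\[
\nabla_{X_\theta}\Phi=X_\theta\Phi-\Phi\circ T(\theta)+c\,\beta(\theta)\Phi .
\]
Here $T$ is the Virasoro field, and the scalar $\beta(\theta)$ is the same for the three algebras.
\end{cbaxiom}

\begin{cbaxiom}[Sewing]
Smooth a node with parameter $q$. Let $\Phi$ be a block of the normalization, with a simple module and its dual at the two branches. For dual bases $u_i,u^i$, the series $\sum_i\Phi(\,\cdot\otimes q^{T_0}u_i\otimes u^i)$ converges to a block of the smoothed curve. Summed over the simple modules, this is an isomorphism. It commutes with the connections up to $c$ times a scalar one--form that is the same for the three algebras. Sewings at different nodes commute.
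\end{cbaxiom}

The scalar terms are removed by twisting with a power of the Hodge line proportional to $c$ \cite{BK,AU2}. The blocks then become representations of a central extension of the mapping class group, and the extension acts by scalars of modulus one. Sewing becomes an isomorphism of local systems. Metrics will always refer to these twisted spaces.

\begin{cbaxiom}[Unitarity]
The spaces $\LL$ carry flat positive Hermitian metrics, invariant under permutations of the markings, for which sewing is an isometry from the orthogonal sum.
\end{cbaxiom}

Indeed, $\LL$ is the Reshetikhin--Turaev modular functor \cite{AU3}, which is unitary \cite{Tu}. Gluing preserves the metrics up to a positive factor depending on the label \cite[Section~12]{AP}. This factor is removed by rescaling the metric by a constant for each marked point.

The space $\FF$ is a line, supported on vectors of total $\sN_0$--charge $1-g$ \cite{AU1}. The space $\VV$ has dimension $(2r)^g$ if its labels are balanced, and is zero otherwise. By CB3 it suffices to know this in genus zero. There the block is given by the lattice intertwining operators \cite{DL}. Up to factors of modulus one, it is
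\begin{equation}\label{e:free}
e^{\kappa_1}\otimes\dots\otimes e^{\kappa_n}\longmapsto\prod_{i<j}(z_i-z_j)^{\kappa_i\kappa_j/2r},\qquad \textstyle\sum\kappa_i=-2 .
\end{equation}
The genus zero block of $\cF$ is similarly $\pm\prod(z_i-z_j)^{n_in_j}$ on the extremal vectors of charges $n_i$ with $\sum n_i=1$.

Now attach a pair $(\ell_i,m_i)$ to each marking, and put
\[
\HH=\Hom(\LL\otimes\FF,\VV).
\]
The central charges cancel, so $\HH$ is flat and its sewing isomorphisms are horizontal. The inclusion $V\subset U_0$ commutes with changes of coordinate, because the modes $\sT_p$ with $p\ge0$ kill $V$. Hence a block $\Phi\in\LL\otimes\FF$ and a vector $u\in\bigotimes M_{\ell_i,m_i}$ give a block $\Phi(u\otimes\cdot\,)\in\VV$. This defines $\Psi(u)\in\HH$.

By CB2 and the residue theorem,
\begin{equation}\label{e:ward}
\begin{gathered}
\nabla_{X_\theta}\Psi(u)=\Psi(\sT(\theta)u),\qquad \Psi(\sQ_0u)=0,\\
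\Psi(\sG(\theta)u)=0\quad\text{if }X_\theta=0 .
\end{gathered}
\end{equation}
Here operators are summed over the markings. Since $\sT_0^U=\sT_0+\sT_0^V$, CB3 gives
\begin{equation}\label{e:sew}
\Psi_q(u)=\sum_{\ell,m}\sum_i\Psi\big(u\otimes q^{\sT_0}u_i\otimes u^i\big).
\end{equation}
In this formula $u_i,u^i$ are dual bases of $M_{\ell,m}$ and $M_{\ell,-m}$. The inner sum lies in the summand of $\HH$ that has the pair $(\ell,m)$ at the node.

\subsection{The holomorphic forms}
Let $\bmm\in I^n$ be balanced, and attach the pair $(\ell(m_i),m_i)$ to $p_i$. The lowest weights of $U_{\ell(m)}$ and $V_m$ agree, so $\HH$ descends to a local system on $\cM_{g,n}$. By CB3, the monodromy around each boundary divisor has order dividing $4r$. Hence $\HH$ extends to a local system on $\M{g}{n}(d)$.

Put $\phi=\phi_{m_1}\otimes\dots\otimes\phi_{m_n}$ and define
\[
\alpha_{g,\bmm}(X_{\theta_1},\dots,X_{\theta_D})=\Psi\big(\sG(\theta_1)\cdots\sG(\theta_D)\phi\big).
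\]

\begin{proposition}\label{p:alpha}
\begin{itemize}
\item[(i)] This is a closed holomorphic $\HH$--valued $D$--form on $\M{g}{n}(d)$.
\item[(ii)] Its restriction to the nonseparating boundary divisor is
\[
\sum_{m\in I}\varepsilon_m\,\alpha_{g-1,(\bmm,m,-m)},\qquad |\varepsilon_m|=1,
\]
with the $m$--th term in the summand $(\ell(m),m)$. On a separating divisor, let $m\in\ZZ/2r$ be the label that balances both sides. The restriction is $\varepsilon\,\alpha_{g_1,(\bmm_1,m)}\wedge\alpha_{g_2,(\bmm_2,-m)}$ with $|\varepsilon|=1$ if $m\in I$, and zero otherwise.
\item[(iii)] In genus zero, $\alpha_{0,\bmm}\ne0$ for $\bmm=(a+1,b+1,-a-b-1)$ with $a,b\ge0$ and $a+b\le k$. It is also nonzero for $\bmm=(1-r,1-r,-1)$ and, if $r\ge3$, for $\bmm=(2,2,-1,-1)$.
\end{itemize}
\end{proposition}

\begin{proof}
The operators $\sG(\theta)$ anticommute. By the last identity of \eqref{e:ward}, $\alpha$ is therefore a well defined form on the space of curves with coordinates.

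Write $\sG^i=\sG(\theta_i)$. We have $[\sQ_0,\sG(\theta)]=\sT(\theta)$ and $[\sT(\theta),\sG(\theta')]=\sG([\theta,\theta'])$, where the bracket is the one with $[X_\theta,X_{\theta'}]=X_{[\theta,\theta']}$. Since $\sQ_0\phi=0$,
\begin{align*}
\sQ_0\sG^0\cdots\sG^D\phi={}&\sum_j(-1)^j\,\sT(\theta_j)\,\sG^0\cdots\widehat{\sG^j}\cdots\sG^D\phi\\
&+\sum_{i<j}(-1)^{i+j}\,\sG([\theta_i,\theta_j])\,\sG^0\cdots\widehat{\sG^i}\cdots\widehat{\sG^j}\cdots\sG^D\phi .
\end{align*}
Apply $\Psi$ and use \eqref{e:ward}. The left side gives zero, and the right side gives Cartan's formula for $d\alpha$. So $\alpha$ is closed. Since $\sG_p\phi_m=0$ for $p\ge0$, its contraction with any change of coordinates vanishes. Hence it descends to $\cM_{g,n}$.

By Hartogs' theorem it suffices to extend $\alpha$ over curves with one node. The logarithmic cotangent space is $H^0(C,\omega_C^2(\sum p_i))$. Under this identification, the value of $\alpha$ at distinct smooth points $y_1,\dots,y_D\in C$ is the correlation function $\Psi(\sG(y_1)\cdots\sG(y_D)\phi)$, defined by CB1. Such evaluations span the dual of $\Lambda^DH^0(C,\omega_C^2(\sum p_i))$, also when $C$ is nodal.

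By \eqref{e:sew} and $\sT_0\ge0$, these values are holomorphic in $s=q^{1/d}$. So $\alpha$ has at most a logarithmic pole. At $s=0$ only the terms $u_i=\phi_m$ survive. What remains is a sum of correlation functions on the normalization, with $\phi_m$ and $\phi_{-m}$ at the two branches.

By Lemma~\ref{l:ground}, these quadratic differentials have at most simple poles at the branches. This means that the residue of $\alpha$ vanishes, which proves (i). It also identifies the restriction of $\alpha$ with the forms of the normalization. In the separating case we use that $\Psi$ is supported on total $\sJ_0$--charge $k(1-g)/r$, and that $\sG$ has charge $-1$. So exactly $D_i$ of the points $y_j$ must lie on the $i$--th component. This proves (ii).

For (iii) it suffices to find a block in $\LL\otimes\FF$ that is nonzero on a suitable vector. In the first case take
\[
(v_a\otimes\vac)\otimes(v_b\otimes\vac)\otimes(v_{-a-b}\otimes\fc).
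\]
The invariant trilinear form of $\mathfrak{sl}_2$ is nonzero on $v_a\otimes v_b\otimes v_{-a-b}$. It extends to a block because $a+b\le k$.

In the second case, the vector $\sE_{-1}^k\vac\otimes\fb$ has charge $2r-2$ and weight $r-1$. It is therefore a multiple of $\phi_{-1}\otimes e^{2r-2}$. Use it at $p_3$, and use $v_{-k}\otimes\fc$ at $p_1$ and $p_2$. Take a function with a simple pole at $p_3$ and a zero at $p_1$. Its Ward identity turns $v_{-k}\otimes v_{-k}\otimes\sE_{-1}^k\vac$ into a nonzero multiple of $v_{-k}\otimes\sE_0^kv_{-k}\otimes\vac$, on which the block is nonzero.

In the third case, $r\sG_{-1}(v_1\otimes\vac)=\sF_0v_1\otimes\fb$, and the block is nonzero on $\sF_0v_1\otimes v_1\otimes\vac\otimes\vac$. In all three cases the fermionic factor is nonzero by the formula following \eqref{e:free}.
\end{proof}

\section{Spin structures as parity operators}\label{sec:parity}

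In this section $C$ is smooth, and the labels $m_i\in\ZZ/2r$ are balanced but otherwise arbitrary.

\subsection{Loop operators}
Let $\gamma$ be an oriented simple closed curve. Sewing decomposes $\VV$ as $\bigoplus_m\VV_m^\gamma$, where $m$ is the label of the branch on the right of $\gamma$. Let $Z_\gamma$ act on $\VV^\gamma_m$ by $\xi^m$. For a small loop around $p_i$ it is the scalar $\xi^{m_i}$. Three facts follow from CB3.
\begin{itemize}
\item A mapping class $f$ conjugates $Z_\gamma$ to $Z_{f\gamma}$.
\item The operators of disjoint curves commute. For curves as in \eqref{e:wsum} we have $\prod Z_{\gamma_i}=\xi^{2h-2+b}$.
\item Up to an overall scalar, $T_\gamma$ acts on $\VV^\gamma_m$ by $e^{\pi\im m^2/2r}$. We choose the handedness of the twists so that this sign is correct.
\end{itemize}
Fix a geometric symplectic basis $A_i,B_i$ with $\br{A_i,B_i}=1$.

\begin{lemma}\label{l:heis}
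We have $Z_{A_i}Z_{B_i}=\xi Z_{B_i}Z_{A_i}$.
\end{lemma}

\begin{proof}
Drop the index $i$. Replace $p_1$ by two nearby points with labels $2$ and $m_1-1$. This tensors $\VV$ with a line and does not change $Z_A$ or $Z_B$. Let $p$ be the point with label $2$.

Choose $B'$ meeting $A$ once, so that $B$ and $B'$ bound an annulus whose only marking is $p$. The labels of $B$ and $B'$ differ by $\pm1$. Hence $f=T_{B'}T_B^{-1}$ acts as a multiple of $Z_B^{\pm1}$. The map $f$ pushes $p$ once around the annulus. So $A$ and $f(A)$ also bound an annulus whose only marking is $p$, and $Z_{f(A)}=\xi^{\pm1}Z_A$. Thus $Z_AZ_B=\xi^{\epsilon}Z_BZ_A$ with $\epsilon=\pm1$.

To find the sign, note that any operator $Z$ with $Z_\gamma Z=\xi^sZZ_\gamma$ satisfies
\begin{equation}\label{e:conj}
T_\gamma^{\pm1}\,Z\,T_\gamma^{\mp1}=e^{\pm\pi\im s^2/2r}\,ZZ_\gamma^{\pm s}.
\end{equation}
The oriented curves $T_AB$ and $T_B^{-1}A$ are isotopic. So $Z_BZ_A^\epsilon$ and $Z_AZ_B^\epsilon$ are proportional. Since $2r>2$, this forces $\epsilon=1$.
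\end{proof}

The scalars and the operators $Z_{A_i},Z_{B_i}$ therefore generate a Heisenberg group $\cG$ with $\cG/\CC^*=H_1(C,\ZZ/2r)$. Its commutator is $\xi^{\br{\cdot,\cdot}}$. Since $\dim\VV=(2r)^g$, it acts irreducibly.

\subsection{The operator of a spin structure}
Let $L$ be a spin structure whose types satisfy $a_i\equiv m_i-1\pmod r$.

\begin{proposition}\label{p:parity}
There is a unique operator $P_L$ on $\VV$ of trace one such that
\begin{equation}\label{e:parity}
P_LZ_\gamma=\zeta^{w_L(\gamma)}Z_\gamma^{-1}P_L\qquad\text{for all }\gamma .
\end{equation}
It has the following properties.
\begin{itemize}
\item[(i)] If $\gamma$ is separating, then $P_L=P_{L_1}\otimes P_{L_2}$, where $L_1,L_2$ are the spin structures of the two sides.
\item[(ii)] If $\gamma$ is nonseparating, then $P_L$ maps $\VV^\gamma_m$ to $\VV^\gamma_{2w_L(\gamma)-m}$. On the two summands with $m\equiv w_L(\gamma)\pmod r$, it is one half of the operator of the cut surface.
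\end{itemize}
\end{proposition}

\begin{proof}
For each curve $\gamma$ of the basis, lift $w_L(\gamma)$ to $\ZZ/2r$ and put $Y_\gamma=\xi^{-w_L(\gamma)}Z_\gamma$. By Lemma~\ref{l:heis}, $\VV$ has a basis $|y\rangle$, $y\in(\ZZ/2r)^g$, in which $Y_{A_i}$ multiplies by $\xi^{y_i}$ and $Y_{B_i}$ raises $y_i$ by one. Define
\[
P_L|y\rangle=2^{-g}|{-y}\rangle .
\]
This has trace one and satisfies \eqref{e:parity} for the curves of the basis. By irreducibility, these conditions determine it.

Call $\gamma$ \emph{good} if $Z_\gamma$ lies in $\cG$, has class $[\gamma]$, and satisfies \eqref{e:parity}. The curves of the basis and the loops around the markings are good. If all but one of the boundary curves of a subsurface are good, then so is the last one, by \eqref{e:wsum}. The complement of the $A_i$ is planar, so every curve disjoint from them is good.

Let $\gamma,\delta$ be good and put $s=\br{\gamma,\delta}$. By \eqref{e:conj}, $Z_{T_\gamma\delta}=e^{\pi\im s^2/2r}Z_\delta Z_\gamma^s$. Its inverse is $e^{\pi\im s^2/2r}Z_\delta^{-1}Z_\gamma^{-s}$. Together with \eqref{e:wtwist}, this shows that $T_\gamma\delta$ is good. The same holds for $T_\gamma^{-1}\delta$.

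The pure mapping class group is generated by twists about the $B_i$ and about curves disjoint from the $A_i$ \cite[Chapter~4]{FM}. Every curve can be moved off the $A_i$ by a mapping class. So all curves are good.

For (i), choose a basis adapted to $\gamma$. For (ii), choose a basis with $A_1=\gamma$. Both statements then follow from the formula for $P_L$.
\end{proof}

We will need one more expression for $P_L$. For $x=\sum(u_iA_i+v_iB_i)\in H_1(C,\ZZ/r)$ put
\[
\Theta^L_x=\prod_i\zeta^{-u_iv_i}\,Y_{A_i}^{2u_i}Y_{B_i}^{2v_i}.
\]
A computation in the basis $|y\rangle$ gives
\begin{equation}\label{e:weyl}
\Theta^L_x\Theta^L_{x'}=\zeta^{\br{x,x'}}\Theta^L_{x+x'},\qquad P_L=(2r)^{-g}\sum_x\Theta^L_x .
\end{equation}
If $w_{L'}=w_L+\eta$ with $\eta\in H^1(C,\ZZ/r)$, then
\begin{equation}\label{e:change}
\Theta^{L'}_x=\zeta^{-\eta(x)}\Theta^L_x .
\end{equation}

\subsection{The metric}

\begin{proposition}\label{p:metric}
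The local systems $\HH$ carry flat positive Hermitian metrics, invariant under permutations of the markings, for which sewing is an isometry from the orthogonal sum. The $\Theta_x^L$ are unitary, and $P_L$ is self--adjoint.
\end{proposition}

\begin{proof}
By CB4 it suffices to treat $\Hom(\FF,\VV)$. In genus zero, declare the block \eqref{e:free} and its fermionic analogue to have norm one. Sewing two genus zero curves preserves these norms, as one sees from the leading term when a group of the points $z_i$ collide.

In higher genus, cutting along $A=(A_1,\dots,A_g)$ defines a metric $h_A$ as an orthogonal sum. The $Z_{A_i}$ are unitary for it. Take $f$ as in the proof of Lemma~\ref{l:heis}, supported away from the $A_j$ with $j\ne i$. The curves $A_i$ and $f(A_i)$ are disjoint. Cutting along both shows that $h_A=h_{f(A)}$. Hence $f$ is unitary for $h_A$. It is proportional to $Z_{B_i}^{\pm1}$, which has finite order, so $Z_{B_i}$ is unitary too.

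Every $Z_\gamma$ lies in $\cG$ and has finite order, so it is unitary. Therefore all Dehn twists are unitary, and $h_A$ is invariant under the mapping class group. This group is transitive on cut systems, so $h_A$ does not depend on $A$. Every curve either belongs to a cut system or is disjoint from one, which gives the compatibility with sewing. Finally, the vectors $|y\rangle$ are orthogonal and of equal length, which gives the last assertion.
\end{proof}

\section{Computing the FJRW classes}\label{sec:main}

\subsection{Witten's class}
The operator $P_L$ is canonical. It is therefore a flat endomorphism of the pullback of $\HH$ to the space of smooth spin curves, and it extends over the smooth stack $\Sb_{g,\ba}$. Define
\[
\varpi_{g,\bmm}=\im^{D^2}\br{P_L\,\alpha_{g,\bmm},\alpha_{g,\bmm}},
\]
where the pairing uses the metric on $\HH$ and the product $\beta\wedge\overline{\beta'}$ on forms. This is a smooth, real, closed $(D,D)$--form on $\Sb_{g,a(\bmm)}$.

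\begin{theorem}\label{thm:spin}
There are positive constants $\sigma$ and $\lambda_m$, $m\in I$, such that for all $g$ and all balanced $\bmm\in I^n$
\[
c_{g,a(\bmm)}=\sigma^{g-1}\lambda_{m_1}\cdots\lambda_{m_n}\,[\varpi_{g,\bmm}]\qquad\text{in }H^{2D}(\Sb_{g,a(\bmm)}).
\]
The constants are determined by the genus zero forms with three and four markings.
\end{theorem}

\begin{proof}
We show that, for suitable constants, the right side is a spin system. The theorem then follows from Theorem~\ref{thm:rec}.

The forms $\varpi$ satisfy S1, because a permutation changes $\alpha$ only by a sign. They satisfy S2 by Propositions~\ref{p:alpha}(ii), \ref{p:parity}(i) and \ref{p:metric}.

Consider a nonseparating node with winding number $w$. By Propositions~\ref{p:alpha}(ii) and \ref{p:parity}(ii), the terms of $\alpha$ with labels $m$ and $m'$ can pair nontrivially only if
\[
\ell(m)=\ell(m')\qquad\text{and}\qquad m'=2w-m .
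\]
The first condition says that $m'=\pm m$. At a narrow node $2w\ne0$ in $\ZZ/2r$, so $m'=m$ and $m\equiv w\pmod r$. The factor one half in Proposition~\ref{p:parity}(ii) now gives S3.

Next we choose the constants. By S1 and S2, the three--point values of $\varpi$ define a commutative Frobenius algebra with basis $f_m$, $m\in I$, and $\eta(f_m,f_{-m})=1$. The product $f_mf_{m'}$ is zero if $a(m)+a(m')>k$. Otherwise it is a nonnegative multiple of $f_{m+m'-1}$. By Proposition~\ref{p:alpha}(iii), this multiple is positive if one of $m,m'$ lies in $\{1,\dots,r-1\}$, and also if $m=m'=r+1$.

It follows that a positive multiple $e_1$ of $f_1$ is an idempotent acting invertibly, so it is the unit. Let $\epsilon$ be the positive multiple of $f_{r+1}$ with $\epsilon^2=e_1$. For $r\ge3$ let $x=\tau f_2$ with $\tau>0$. Define $\lambda_m>0$ by
\[
e_m:=\epsilon^jx^a=\lambda_mf_m,\qquad m=a+1+jr,\quad 0\le a\le k,\quad j\in\{0,1\}.
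\]
Then $e_me_{-m}=e_{-1}$, so the number $\sigma=\lambda_m\lambda_{-m}=\eta(e_1,e_{-1})$ does not depend on $m$. Consequently the classes
\[
\Omega_{g,\bmm}=\sigma^{g-1}\lambda_{m_1}\cdots\lambda_{m_n}[\varpi_{g,\bmm}]
\]
still satisfy S1--S3. Their three--point values with $D=0$ are $1$.

These classes are proportional to $\tau^{rD}$. In genus zero $P_L=1$, so $\varpi_{0,(2,2,-1,-1)}$ has positive integral by Proposition~\ref{p:alpha}(iii). We choose $\tau$ so that $\Omega_{0,(2,2,-1,-1)}$ has degree $1/r$.

It remains to compute the locally constant function $\Omega_{1,(1)}$. It equals $1$ for nontrivial $L$, by S3. By \eqref{e:weyl} and \eqref{e:change}, the sum of $P_L$ over the $r$ spin structures with $w_L(A_1)=0$ is
\[
\tfrac12\sum_{u\in\ZZ/r}Z_{A_1}^{2u}.
\]
This operator vanishes on $\VV^{A_1}_m$ for all $m\in I$. When $A_1$ is pinched, $\alpha_{1,(1)}$ lies in these summands. So the $r$ corresponding values of $\Omega_{1,(1)}$ add up to zero. Of these, $r-1$ are equal to $1$, and the value at the trivial structure is $1-r$. This proves S4.
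\end{proof}

From now on we multiply $\alpha_{g,\bmm}$ by $(\sigma^{g-1}\prod\lambda_{m_i})^{1/2}$. Then $\varpi_{g,\bmm}$ represents Witten's class.

\subsection{Arbitrary admissible groups}
Take $W$, $G$ and $h_1,\dots,h_n$ as in Section~\ref{ss:fermat}. For each $j$ choose balanced labels of types $\ba^{(j)}$. Let $\alpha_W$ be the wedge product of the $N$ resulting forms, and let $D$ be its degree. It takes values in the tensor product of their local systems. Put
\[
P_{\bL}=P_{L_1}\otimes\dots\otimes P_{L_N},\qquad R_G=|G|^{-g}\sum_{\bL}P_{\bL},
\]
where $\bL$ runs over the $(W,G)$--structures. Then $R_G$ is a flat self--adjoint endomorphism over $\M{g}{n}(d)$. It glues the holomorphic and antiholomorphic blocks, and we call $\im^{D^2}\br{R_G\alpha_W,\alpha_W}$ the \emph{Gepner form} of $(W,G)$.

The dual group $G^T$ is the orthogonal complement of $G$ for the pairing $\sum_jx_jy_j/r_j\in\QQ/\ZZ$ on $G_{max}$. For $x=(x_j)\in H_1(C,G_{max})$ put $\Theta_x^{\bL}=\bigotimes_j\Theta^{L_j}_{x_j}$.

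\begin{theorem}\label{thm:fjrw}
For every Fermat polynomial $W$, every admissible group $G$, every genus and all narrow insertions,
\[
\Lambda^{W,G}_{g,n}(h_1,\dots,h_n)=\left[\,\im^{D^2}\br{R_G\,\alpha_W,\alpha_W}\,\right].
\]
For any one $(W,G)$--structure $\bL$ we have
\begin{equation}\label{e:RG}
R_G=2^{-Ng}|G^T|^{-g}\sum_{x\in H_1(C,G^T)}\Theta^{\bL}_x .
\end{equation}
Moreover, $R_{G+G^T}$ is the nonnegative square root of $R_G^2$.
\end{theorem}

\begin{proof}
The expression $\im^{D^2}\beta\wedge\overline{\beta'}$ is multiplicative under wedge products. So the first formula follows from \eqref{e:fjrw} and Theorem~\ref{thm:spin}.

The other $(W,G)$--structures are the translates of $\bL$ by $H^1(C,G)$. Sum \eqref{e:weyl} over them, using \eqref{e:change}. This keeps the terms with $x\in H_1(C,G^T)$ and multiplies them by $|G|^{2g}$. Since $|G|\,|G^T|=\prod r_j$, we obtain \eqref{e:RG}.

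Put $G_0=G\cap G^T$, the dual of $G+G^T$. Squaring \eqref{e:RG} and using \eqref{e:weyl} gives
\[
R_G^2=4^{-Ng}\sum_{x\in H_1(C,G_0)}\Theta_x^{\bL}.
\]
The pairing vanishes on $G_0$, so $x\mapsto\Theta^{\bL}_x$ is a unitary representation of $H_1(C,G_0)$. Let $\Pi$ be the orthogonal projection onto its invariants. Then $R_G^2=4^{-Ng}|G_0|^{2g}\Pi$. On the other hand, \eqref{e:RG} for the group $G+G^T$ gives $R_{G+G^T}=2^{-Ng}|G_0|^g\Pi$.
\end{proof}

\begin{corollary}\label{cor:positive}
For narrow $h_1,\dots,h_n\in G$, the two classes $\Lambda^{W,G+G^T}_{g,n}\pm\Lambda^{W,G}_{g,n}$ have nonnegative degree on every $D$--dimensional subvariety of $\M{g}{n}$. Consequently
\[
\left|\br{\tau_{b_1}(h_1)\cdots\tau_{b_n}(h_n)}_g^{W,G}\right|\le\br{\tau_{b_1}(h_1)\cdots\tau_{b_n}(h_n)}_g^{W,G+G^T}.
\]
If $G^T\subset G$, all narrow descendant invariants of $(W,G)$ are nonnegative.
\end{corollary}

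\begin{proof}
By Theorem~\ref{thm:fjrw}, the operators $R_{G+G^T}\pm R_G$ are nonnegative. The corresponding forms are therefore locally sums of forms $\im^{D^2}\beta\wedge\bar\beta$ with $\beta$ holomorphic. These restrict to nonnegative measures on $D$--dimensional subvarieties. The classes $\psi_i$ are nef, so their monomials are limits of effective cycles.
\end{proof}

\subsection{Examples}
For $(x^4+y^4+z^2,G_{max})$ the whole state space is narrow. So Theorem~\ref{thm:fjrw} reconstructs, in all genera, the CohFT whose genus zero part is reconstructed in \cite{BP}.

For the quintic $W=x_1^5+\dots+x_5^5$ with $G=\br{\jw}$, the primary invariants are
\[
\br{\tau_0(2\jw)^n}_g^{W,G}=5^{-g}\int_{\cM_{g,n}}\ \sum_{L^{\otimes5}\cong\omega_C(-p_1-\dots-p_n)}\varpi(L)^{\wedge5},
\]
where $n\equiv2g-2\pmod5$ and $\varpi$ is the form for $r=5$ with all types equal to $1$. The integral converges absolutely, because $\varpi$ extends smoothly to the compactification. The preprints \cite{Q1,Q2} establish the Landau--Ginzburg/Calabi--Yau correspondence for the quintic in all genera. Through it, these integrals also describe the Gromov--Witten theory of the quintic threefold. Our proofs do not use that correspondence.

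Here $G+G^T=G_{max}\cap\SL(5,\CC)$ is the group of the mirror pair. By Corollary~\ref{cor:positive}, its narrow invariants are nonnegative and bound those of the quintic. The bound is attained. By W1 and W3, $24\br{\tau_1(\jw)}_1$ equals $((-4)^5+24)/5=-200$ for the quintic and $200$ for the mirror pair.

\end{document}
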